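\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\re}{\textup{Re}}
\newcommand{\im}{\textup{Im}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A converse to Montgomery's conjecture]{A converse to Montgomery's conjecture on the zeros of Epstein zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(s,Q)$ be the Epstein zeta function of a real positive definite quadratic form $Q$. Montgomery conjectured that almost all complex zeros of $E(s,Q)$ lie on the critical line when $Q$ is an integral binary form. We prove the converse: if $Q$ is binary and almost all the zeros lie on the critical line, then $Q$ is proportional to an integral form. No Diophantine condition is imposed. We also show that for almost every form in any number $n\geq 2$ of variables, at least $(1+o(1))T/(4\pi\delta)$ zeros with $T\le \im(s)\le 2T$ satisfy $\re(s)>n/4+\delta$, whenever $\delta\to0$ and $\delta\log T\to\infty$. In particular, a positive proportion of the zeros are off the critical line.
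\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a positive definite quadratic form in $n\geq 2$ variables with real coefficients. Its zeta function, introduced by Epstein \cite{Ep}, is given for $\re(s)>n/2$ by
$$E(s,Q):=\sum_{v\in\mathbb{Z}^n\setminus\{0\}}\frac{1}{Q(v)^s}.$$
The function $(s-n/2)E(s,Q)$ is entire and grows polynomially in vertical strips. Writing $Q^{-1}$ for the dual form, one has
$$\pi^{-s}\Gamma(s)E(s,Q)=(\det Q)^{-1/2}\pi^{s-n/2}\Gamma(n/2-s)E(n/2-s,Q^{-1}),$$
so the critical line is $\re(s)=n/4$. The number of zeros with $T\leq \im(s)\leq 2T$ is asymptotic to $\pi^{-1}T\log T$ (see \cite{St}). We put
$$N_E(\sigma,T)=\left|\{\rho=\beta+i\gamma:\ E(\rho,Q)=0,\ \beta>\sigma,\ T\leq\gamma\leq 2T\}\right|,$$
counting with multiplicity. We call $Q$ \emph{rational} (respectively \emph{algebraic}) if some positive multiple of $Q$ has rational (respectively algebraic) coefficients.

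The rational binary forms have been studied extensively. For these, $E(s,Q)$ is a linear combination of Hecke $L$-functions. When the class number exceeds one, Davenport and Heilbronn \cite{DaHe} found infinitely many zeros in $\re(s)>1$, and Voronin \cite{Vo} found $\gg T$ zeros in every strip inside $1/2<\re(s)<1$. Lee \cite{Le} obtained an asymptotic formula for the latter count, and error terms were given by Gonek and Lee \cite{GoLe} and by Lamzouri \cite{La1}. Closer to the critical line, Lamzouri and Lee \cite{LaLe} proved that
\begin{equation}\label{LL}
N_E(1/2+\delta,T)\asymp \frac{T}{\delta\sqrt{\log(1/\delta)}}
\end{equation}
when $\log\log T\leq 1/\delta\leq(\log T)^{\nu}$, for some $\nu>0$.

All these zeros are expected to be exceptional. Montgomery conjectured that for a rational binary form, almost all zeros lie on the critical line. Bombieri and Hejhal \cite{BoHe} proved this under the Generalized Riemann Hypothesis and a spacing hypothesis. Unconditionally, a positive proportion of the zeros are on the line \cite{Re}; see \cite{La2} for recent progress on the analogous problem for Dirichlet $L$-functions.

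The argument of Bombieri and Hejhal depends on the Euler products of the Hecke $L$-functions. It is natural to ask whether their conclusion really requires this arithmetic, or whether it could hold for other forms, which satisfy the same functional equation. Much less is known here. Str\"ombergsson and S\"odergren \cite{StSo} showed that for almost all $Q$ there are infinitely many zeros in $\re(s)>n/2$, but only $O(T)$ zeros can lie to the right of a fixed line $\re(s)=\sigma>n/2$. Our main result answers the question for every binary form.

\begin{thm}\label{Main}
Let $Q$ be a real positive definite binary quadratic form which is not rational. Then
\begin{equation}\label{MainEst}
\limsup_{T\to\infty}\frac{1}{T\log T}\,N_E\Big(\frac12+\frac1{\log T},\,T\Big)>0.
\end{equation}
If $Q$ is moreover algebraic, then \eqref{MainEst} holds with $\liminf$ in place of $\limsup$.
\end{thm}

Thus if almost all zeros of $E(s,Q)$ lie on the critical line, then $Q$ is rational. For example, a positive proportion of the zeros attached to $x^2+\sqrt2\,y^2$ are off the line.

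\begin{rem}
One should not expect a positive $\liminf$ for every irrational form. Indeed, if Montgomery's conjecture is true, then by continuity of the zeros and Baire's theorem the $\liminf$ vanishes for a dense set of irrational forms.
\end{rem}

For typical forms we obtain a more precise result, valid in all dimensions. We call $Q$ \emph{Diophantine} if for each $k$ there is a constant $A_k$ such that $|P(Q)|\geq H^{-A_k}$ whenever $H\geq2$ and $P\ne 0$ is a homogeneous integer polynomial of degree $k$ and height at most $H$ in the coefficients of $Q$. By the Borel--Cantelli lemma, almost every form is Diophantine.

\begin{thm}\label{Generic}
Let $Q$ be a Diophantine positive definite form in $n\geq2$ variables. If $\delta\to0$ and $\delta\log T\to\infty$, then
\begin{equation}\label{GenericEst}
N_E(n/4+\delta,T)\geq (1+o(1))\frac{T}{4\pi\delta}.
\end{equation}
In particular, $N_E(n/4+1/\log T,T)\gg T\log T$ for all large $T$.
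\end{thm}

The factor $\sqrt{\log(1/\delta)}$ in \eqref{LL} is therefore absent for a typical form.

\begin{rem}
The Gaussian model used in Section \ref{SecGeneric} suggests that \eqref{GenericEst} is an equality. For $n=2$ it also suggests that a proportion $1/\sqrt3$ of the zeros are on the line. We prove neither statement. We also do not obtain a classification of all forms when $n\geq3$.
\end{rem}

The asymptotic formulas quoted above rest on mean square or zero density estimates for the function itself. Our proofs use neither. We show that if $E(s,Q)$ has few zeros to the right of a given line, then beyond that line it inherits the zeros of a very short partial sum. We then produce zeros of the partial sum by a resonance argument.

\section{Strategy of proof of Theorem \ref{Main} and key ingredients}

We rescale $Q$ so that $Q(v)\geq1$ for all non-zero $v\in\mathbb{Z}^n$. Implied constants may depend on $Q$. Let $\PP$ be the set of primitive vectors, taken modulo sign, and put
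$$F(s):=\frac{E(n/4+s,Q)}{2\zeta(n/2+2s)}=\sum_{v\in\PP}Q(v)^{-n/4-s}.$$
In $\re(s)>0$, the zeros of $F(s)$ are those of $E(n/4+s,Q)$. We write $N(\delta,T)=N_E(n/4+\delta,T)$.

Throughout, $T$ is large, $L=\log T$, $1/L\leq\delta\leq1/10$ and $G=\delta L$. We also let $X=T^{\eps}$ with $0<\eps\leq1$, and define
$$\PP_X=\{v\in\PP: Q(v)\leq X\},\qquad D(s)=\sum_{v\in\PP_X}Q(v)^{-n/4-s}.$$
For $v\in\PP$ set
$$x_v=\delta\log Q(v),\qquad \mu(v)=\delta\,Q(v)^{-n/2}.$$
We regard $\mu$ as a measure on $\PP$. Counting primitive lattice points in ellipsoids gives a constant $\kappa=\kappa(Q)>0$ such that
\begin{equation}\label{Mass}
\mu\{v:\ x\leq x_v\leq x'\}=\kappa(x'-x)+O(\delta)\qquad(0\leq x\leq x').
\end{equation}
We shall study the rescaled partial sum
$$h_t(z):=\sqrt{\delta}\,D(\delta z+it)=\sum_{v\in\PP_X}\sqrt{\mu(v)}\,e^{-zx_v}Q(v)^{-it},$$
where $t$ is uniformly distributed in $[T,2T]$. We denote the corresponding probability and expectation by $\pr_T$ and $\ex_T$.

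The first ingredient compares $F'/F$ with $D'/D$.

\begin{pro}\label{Compare}
Suppose that
\begin{equation}\label{MeanSq}
\ex_T\big(|h_t(z)|^2+|h_t'(z)|^2\big)\ll1\qquad(\re(z)\geq1).
\end{equation}
There is a function $U\geq0$ on $\re(s)>\delta+1/L$, harmonic away from the zeros and the pole of $F$, such that for $\re(z)>1+1/G$ we have
\begin{equation}\label{CompareEst}
\Big|h_t(z)\,\delta\frac{F'}{F}(\delta z+it)-h_t'(z)\Big|\leq G\exp\Big(1-\eps G(\re(z)-1)+U(\delta z+it)\Big).
\end{equation}
Moreover, for $\delta+1/L<\sigma\leq1$,
\begin{equation}\label{UMean}
\int_{T-1}^{2T+1}U(\sigma+it)\,dt\ll T+\sigma N(\delta,T).
\end{equation}
The implied constant depends only on $Q$ and on the constant in \eqref{MeanSq}.
\end{pro}

The approximation of a logarithmic derivative by a short sum goes back to Littlewood and Selberg (see \cite[Chapter XIV]{Ti}). The point of Proposition \ref{Compare} is that only the number of zeros enters, and not their distance from the line. That such a statement should hold was suggested by the relation between off-line zeros and the negative index of Weil's quadratic form \cite{Bo}, \cite{AlFu}.

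To compute moments of $h_t$ we need to describe the multiplicative relations among the numbers $Q(v)$ that are visible at height $T$. Let $K\geq1$ and suppose that $X\leq T^{1/(10nK)}$. A \emph{model of order $K$} is a map $q$ from $\PP_X$ to an abelian group, taking each value at most twice, such that for all $u_1,\dots,u_K,u_1',\dots,u_K'\in\PP_X$ we have
\begin{equation}\label{Model}
\Big|\log\frac{Q(u_1)\cdots Q(u_K)}{Q(u_1')\cdots Q(u_K')}\Big|\quad
\begin{cases}\leq T^{-3/2}&\text{if }\prod q(u_i)=\prod q(u_i'),\\ \geq T^{-2/3}&\text{otherwise.}\end{cases}
\end{equation}
It is then also a model of every smaller order. Let $j\leq K$, and consider $2j$ sums of the shape $\sum_{v\in\PP_X}a_vQ(v)^{-it}$ with $a_v\ll\sqrt{\mu(v)}$. Since $\sum_{v\in\PP_X}\sqrt{\mu(v)}\ll X^{n/4}$, termwise integration shows that the mean of the product of $j$ of them with the conjugates of the others equals
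\begin{equation}\label{Diagonal}
\sum_{q(u_1)\cdots q(u_j)=q(u_1')\cdots q(u_j')}(\text{product of the coefficients})+O\big(T^{-1/4}\big).
\end{equation}
In particular, by \eqref{Mass}, the existence of a model implies \eqref{MeanSq}.

Now let $\tau>0$, let $k\ge 2$, and suppose we are given a model of order $2k+1$. A \emph{$(\tau,k)$-resonator} is a set $\V\subset\{v\in\PP_X:1\leq x_v\leq2\}$ with $\mu(\V)\geq\tau$, together with pairwise disjoint sets $\Or(v)\subset\PP_X$ for $v\in\V$, such that $v\in\Or(v)$, $|\Or(v)|\leq12$, and the following two conditions hold.
\begin{enumerate}[(a)]
\item For $1\leq j\leq2k$, consider the solutions of
\begin{equation}\label{Relation}
q(w)q(v_1)\cdots q(v_j)=q(w')q(v_1')\cdots q(v_j')
\end{equation}
with $w,w'\in\PP_X$, $v_i,v_i'\in\V$, and $v_i\neq v_l'$ for all $i,l$. Give such a solution the weight $\mu(w')\mu(v_1')\cdots\mu(v_j')$. Call it \emph{regular} if $j=1$, $w'\in\Or(v_1)$ and $w\in\Or(v_1')$. Then the irregular solutions have total weight at most $\delta$.
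\item For each group element $r$, the function $\nu_r(v)=|\{w\in\Or(v):q(w)=rq(v)\}|$ is either constant on $\V$, or supported on a set of $\mu$-measure at most $1/k$.
\end{enumerate}

\begin{pro}\label{Zeros}
For each $\tau>0$ there exist an integer $k(\tau)>1/\tau$ and constants $c_1>0$ and $0<r_0\leq1/4$, depending only on $Q$ and $\tau$, with the following property. If $\delta$ is small enough and a $(\tau,k(\tau))$-resonator exists, then with $\pr_T$-probability at least $c_1$ the function $h_t$ has exactly one zero in $|z-5|<r_0$ and satisfies $|h_t|\geq1$ on $|z-5|=r_0$.
\end{pro}

The last ingredient is arithmetic, and is the only place where irrationality is used.

\begin{pro}\label{Arith}
Let $Q$ be a binary form which is not rational. There exist $\eps,\tau_1,\tau_2>0$ and an unbounded set $\mathcal{T}$ with the following property. Fix $G\geq3/\eps$. Then for all large $T\in\mathcal{T}$, a $(\tau,k(\tau))$-resonator exists for $\tau=\tau_1$ or $\tau=\tau_2$. If $Q$ is algebraic, one can take $\mathcal{T}=[2,\infty)$.
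\end{pro}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $G$ be a large constant, let $T\in\mathcal{T}$ be large, and put $\delta=G/L$. It suffices to show that $N(\delta,T)\gg T/\delta$, so we may assume that $N(\delta,T)\leq T/\delta$.

By \eqref{UMean} and Markov's inequality, there is a constant $C_0$, independent of $G$, such that $U(5\delta+it)\leq C_0$ outside a set of probability $c_1/2$. By Propositions \ref{Zeros} and \ref{Arith}, there is therefore a set of $t\in[T,2T]$ of measure at least $c_1T/2$ on which both this bound and the conclusion of Proposition \ref{Zeros} hold.

Take such a $t$, and suppose that $F(\delta z+it)$ has no zero in $|z-5|<1$. Harnack's inequality then gives $U(\delta z+it)\leq3C_0$ on the circle $|z-5|=r_0$. Hence on this circle \eqref{CompareEst} yields
$$\Big|\delta\frac{F'}{F}(\delta z+it)-\frac{h_t'}{h_t}(z)\Big|\leq G\exp(1+3C_0-3\eps G)<1,$$
provided $G$ is large enough. This contradicts the argument principle, since $h_t$ has one zero inside the circle and $F(\delta z+it)$ has none.

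Thus $F$ has a zero within $\delta$ of $5\delta+it$. A given zero accounts for a set of $t$ of measure at most $2\delta$. Discarding those $t$ within $1$ of the endpoints, we obtain $N(\delta,T)\geq(c_1T/2-2)/(2\delta)$.
\end{proof}

\section{Proof of Proposition \ref{Compare}}

Put $\sigma_1=\delta+1/L$, write $s=\sigma+it$, and let
$$g(s):=D(s)\frac{F'}{F}(s)-D'(s)=(F-D)'(s)-(F-D)(s)\frac{F'}{F}(s).$$
Fix $A=A(Q)$ so large that the first term of the Dirichlet series of $F$ dominates for $\sigma\geq A$. The second expression for $g$ gives
\begin{equation}\label{FarRight}
g(s)\ll X^{A-\sigma}\qquad(\sigma\geq A).
\end{equation}

For $l\in\mathbb{Z}$ let $L_l=L+\log(|l|+2)$. We apply Landau's lemma \cite[\S3.9, Lemma $\alpha$]{Ti} to $(s-n/4)E(n/4+s,Q)$ on a disc of fixed radius centred at $A+il$, and use the bound $(\zeta'/\zeta)(n/2+2s)\ll1/\sigma$. This gives, for $\delta\leq\sigma\leq A$ and $l\leq t\leq l+1$,
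\begin{equation}\label{Local}
\frac{F'}{F}(s)=\sum_{\rho\in\mathcal{Z}_l}\frac1{s-\rho}-\frac1{s-n/4}+O(L_l).
\end{equation}
Here $\mathcal{Z}_l$ consists of $O(\log(|l|+2))$ zeros of $E(n/4+s,Q)$, and includes all those in this rectangle.

We first deduce a Kolmogorov-type bound,
\begin{equation}\label{Kolm}
\int_l^{l+1}\Big|\frac{F'}{F}(\sigma_1+it)\Big|^{1/2}dt\ll L_l^{1/2}.
\end{equation}
Let $S(s)$ be the part of the sum in \eqref{Local} with $\re(\rho)\leq\sigma_1$. If it is not empty, then $\re (S)>0$ in $\sigma>\sigma_1$. Hence $\re(S^{1/2})$ is a positive harmonic function there, and it is at least $|S|^{1/2}/\sqrt2$. The Poisson integral of its boundary values at $\sigma_1+1+il$ is at most its value at that point, which is at most $|\mathcal{Z}_l|^{1/2}$. This bounds the contribution of $S$. The remaining zeros and the pole are treated in the same way, using the half-plane $\sigma<\sigma_1$. This proves \eqref{Kolm}.

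Next we remove the poles of $g$ with a Blaschke product. For $\sigma>\delta$ define
$$V(s):=\sum_{\rho}\log\Big|\frac{s-\rho^*}{s-\rho}\Big|,\qquad \rho^*=2\delta-\overline{\rho},$$
where $\rho=\beta+i\gamma$ runs over the zeros and the pole of $F$ with $\beta>\delta$. Each term is non-negative. For $\sigma\le 1$ it is $O(|t-\gamma|^{-2})$, and its integral over $t\in\mathbb{R}$ equals $2\pi\min(\sigma-\delta,\beta-\delta)$. Therefore
\begin{equation}\label{VMean}
\int_{T-1}^{2T+1}V(\sigma+it)\,dt\leq2\pi\sigma N(\delta,T)+O(L^2)\qquad(\delta<\sigma\leq1).
\end{equation}

Since the poles of $g$ are simple, the function
$$u(s):=\log\big(\sqrt\delta\,|g(s)|/L\big)-V(s)+(\sigma-\sigma_1)\log X$$
is subharmonic in $\sigma>\delta$. For $\sigma\geq\sigma_1$ we have $e^{-V(s)}/|s-\rho|\leq L$ for every $\rho$ appearing in \eqref{Local}, the pole included. Together with \eqref{FarRight}, this shows that $u(s)\leq\log\log(|t|+3)+O_T(1)$ throughout $\sigma\geq\sigma_1$. Let $W$ be the Poisson integral, for this half-plane, of $u^+(\sigma_1+it)=\max(u(\sigma_1+it),0)$. The Phragm\'en--Lindel\"of principle gives $u\leq W$. Setting $U=V+W$, we obtain
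$$|g(s)|\leq L\,\delta^{-1/2}X^{\sigma_1-\sigma}e^{U(s)}.$$
The left side of \eqref{CompareEst} is $\delta^{3/2}|g(\delta z+it)|$, so \eqref{CompareEst} follows.

It remains to bound the mean of $W$. On the line $\sigma=\sigma_1$ we have $V\geq0$, so
$$u^+\ll1+\delta|D|^2+\delta L^{-2}|D'|^2+L^{-1/2}|F'/F|^{1/2}.$$
As $\delta\geq1/L$, the estimates \eqref{MeanSq} and \eqref{Kolm} give $\int_T^{2T}u^+(\sigma_1+it)\,dt\ll T$. On an arbitrary interval $[l,l+1]$, the trivial bound $|D|+|D'|\leq T^{O(1)}$ and \eqref{Kolm} show that the integral of $u^+$ is $O(L_l)$. Integrating the Poisson kernel, we conclude that
$$\int_{T-1}^{2T+1}W(\sigma+it)\,dt\ll T+L^2\qquad(\sigma_1<\sigma\leq1).$$
Combining this with \eqref{VMean} proves \eqref{UMean}. \qed

\section{Proof of Proposition \ref{Zeros}}

We use a variant of Soundararajan's resonance method \cite{So}, designed to make $h_t'(5)$ large while $h_t(5)$ stays bounded. In this section implied constants may depend on $\tau$ but not on $k$. The notation $o(1)$ refers to $\delta\to0$ with $k$ fixed. Note that $T\geq e^{1/\delta}$, because $\V$ is not empty.

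Let $a_w=\sqrt{\mu(w)}e^{-5x_w}$ and $b_w=-x_wa_w$ be the coefficients of $h_t(5)$ and $h_t'(5)$. Define
$$M_t=\sum_{v\in\V}m_vQ(v)^{-it},\qquad m_v=\lambda\sqrt{\mu(v)}\,(x_v-x_0),$$
where $x_0\in[1,2]$ is chosen so that $\sum_{\V}a_vm_v=0$, and $\lambda>0$ so that $\sum_{\V}m_v^2=1$. We set $m_v=0$ for $v\notin\V$. By \eqref{Mass} and $\mu(\V)\geq\tau$, we have $\sum_{\V}\mu(v)(x_v-x_0)^2\asymp1$. Hence $\lambda\asymp1$ and
\begin{equation}\label{Slope}
-\sum_{v\in\V}b_vm_v=\lambda\sum_{v\in\V}\mu(v)e^{-5x_v}(x_v-x_0)^2\gg1.
\end{equation}

For a sequence $f=(f_w)_{w\in \PP_X}$ and a group element $r$, put
$$S_f=\sum_{w\in\PP_X}f_wQ(w)^{-it},\qquad \Lambda_r(f)=\sum_{v\in\V}m_v\sum_{\substack{w\in\Or(v)\\q(w)=rq(v)}}f_w.$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\Lambda_r(f)|^2\leq\Big(\sum_{v\in\V}m_v^2\nu_r(v)\Big)\sum_{v\in\V}\sum_{\substack{w\in\Or(v)\\q(w)=rq(v)}}|f_w|^2.
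\end{equation}
Since the sets $\Or(v)$ are disjoint, it follows that $\sum_r|\Lambda_r(f)|^2\leq12\sum_w|f_w|^2$.

\begin{lem}\label{Moments}
Suppose that $f_w,f_w'\ll\sqrt{\mu(w)}$ and that $f$ and $f'$ have $\ell^2$ norm $O(1)$. Then for $1\leq j\leq2k$,
$$\ex_T\big(S_f\overline{S_{f'}}\,|M_t|^{2j}\big)=j!\bigg(\sum_{q(w)=q(w')}f_w\overline{f'_{w'}}+j\sum_r\Lambda_r(f)\overline{\Lambda_r(f')}\bigg)+o(1).$$
\end{lem}

\begin{proof}
By \eqref{Diagonal}, we must sum $f_w\overline{f'_{w'}}\prod_i m_{v_i}m_{v_i'}$ over all solutions of \eqref{Relation}, now allowing coincidences $v_i=v_l'$. In each solution, cancel the common elements of the multisets $\{v_i\}$ and $\{v_i'\}$.

If nothing is left, then $q(w)=q(w')$. Since $m_v^2\ll\delta$, the sum over the $v_i$ and $v_i'$ is $j!+o(1)$. This gives the first term.

Suppose next that a regular solution $q(w)q(v)=q(w')q(v')$ is left. Summing over the $j-1$ cancelled elements and over all orderings gives the factor $j!^2/(j-1)!+o(1)$, uniformly in $v$ and $v'$. Moreover, the sum of $|f_wf'_{w'}m_vm_{v'}|$ over regular solutions is $O(1)$, and including the terms $v=v'$ changes it by $O(\delta)$. Grouping by $r=q(w)/q(v')=q(w')/q(v)$ gives the second term.

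Finally, suppose that an irregular solution is left. By \eqref{Model} the products of the values of $\mu$ on its two sides are comparable, so the absolute value of its coefficient is $O_k(1)$ times its weight. The sum over the cancelled elements is $O_k(1)$. By (a), these terms contribute $o(1)$.
\end{proof}

Since $\Or(v)\cap\V=\{v\}$, we have $\Lambda_1(m)=1$ and $\Lambda_r(m)=0$ for $r\neq1$. Taking $f=f'=m$ in the lemma, we get $\ex_T|M_t|^{2j}\asymp j!$ for $2\leq j\leq2k+1$. Let $\pr^*$ and $\ex^*$ refer to the probability measure on $[T,2T]$ with density proportional to $|M_t|^{2k}$. Lemma \ref{Moments}, \eqref{CS} and Cauchy's formula on $|z-5|=2$ give
\begin{equation}\label{Upper}
\ex^*|M_t|^4\ll k^2,\qquad \ex^*|h_t'(5)|^2\ll k,\qquad \ex^*\max_{|z-5|\leq1}|h_t(z)|^2\ll k.
\end{equation}

We claim that for large $k$,
\begin{equation}\label{Key}
\ex^*|h_t(5)|^2\ll1\qquad\text{and}\qquad\big|\ex^*\big(h_t'(5)\overline{M_t}\big)\big|\gg k.
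\end{equation}
For the first estimate we must show that $\sum_r|\Lambda_r(a)|^2\ll1/k$. By \eqref{CS}, this holds for the sum over those $r$ for which $\nu_r$ is supported on a set of measure at most $1/k$. By (b), $\nu_r$ is constant for every other $r$. For such $r$, \eqref{Model} shows that $Q(w)/Q(v)$ is the same, up to a factor $1+O(T^{-3/2})$, for all the pairs $(v,w)$ occurring in $\Lambda_r$. Hence $a_w=c_ra_v(1+O(1/T))$ with $c_r$ independent of $v$. The main term of $\Lambda_r(a)$ is then a multiple of $\sum a_vm_v=0$, and by \eqref{CS} the error terms contribute $O(T^{-2})$ in total.

For the second estimate, note that $\nu_1\geq1$ on $\V$ and that $\mu(\V)\geq\tau>1/k$. Thus $\nu_1$ is constant, and $\Lambda_1(b)=\nu_1\sum b_vm_v+o(1)$. Now apply Lemma \ref{Moments} with $f=b$ and $f'=m$, and use \eqref{Slope}. This proves \eqref{Key}.

Let $A$ be large, and let $p$ be the $\pr^*$-probability that $|h_t'(5)|\geq\sqrt k/A$. By \eqref{Upper}, \eqref{Key} and H\"older's inequality,
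$$k\ll\frac{\sqrt k}{A}\,\ex^*|M_t|+p^{1/4}\big(\ex^*|h_t'(5)|^2\big)^{1/2}\big(\ex^*|M_t|^4\big)^{1/4}\ll\frac kA+kp^{1/4}.$$
So $p\gg1$ for all large $A$. Using Chebyshev's inequality, we may therefore fix $A$, independently of $k$, so that the event
$$\mathcal{E}=\Big\{|h_t(5)|\leq A,\quad|h_t'(5)|\geq\sqrt k/A,\quad\max_{|z-5|\leq1}|h_t(z)|\leq A\sqrt k\Big\}$$
satisfies $\pr^*(\mathcal{E})\gg1$.

Put $r_0=1/(4A^2)$. On $\mathcal{E}$, Cauchy's estimates give, for $|z-5|=r_0$,
$$|h_t(z)-h_t'(5)(z-5)|\leq A+2A\sqrt k\,r_0^2=A+\frac{r_0\sqrt k}{2A},$$
whereas $|h_t'(5)(z-5)|\geq r_0\sqrt k/A$. We now fix $k=k(\tau)>1/\tau$ so large that $r_0\sqrt k/(2A)\geq A+1$. Then $|h_t|\geq1$ on the circle, and by Rouch\'e's theorem $h_t$ has exactly one zero inside it. Finally, the Cauchy--Schwarz inequality gives
$$\pr_T(\mathcal{E})\geq\pr^*(\mathcal{E})^2\,\frac{(\ex_T|M_t|^{2k})^2}{\ex_T|M_t|^{4k}}\gg\frac{k!^2}{(2k)!}.$$
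This completes the proof. \qed

\section{Proof of Proposition \ref{Arith}}

Write $Q(x,y)=ax^2+bxy+cy^2$, scaled so that $a$ is a positive integer. For $v=\pm(x,y)\in\PP$, let $\ell_v$ be the linear form $x^2\mathsf{a}+xy\,\mathsf{b}+y^2\mathsf{c}$ in the variables $\mathsf{a},\mathsf{b},\mathsf{c}$. Thus $\ell_v(a,b,c)=Q(v)$. A non-zero binary quadratic form has at most two projective roots. Therefore
\begin{equation}\label{TwoLines}
\text{each point of }\mathbb{P}^2(\mathbb{C})\text{ lies on at most two of the lines }\ell_v=0.
\end{equation}
We consider two cases.

\smallskip
\noindent\textbf{Case 1}: $Q$ is not algebraic.

One of $b,c$ is transcendental; call it $\theta$. We use the following form of Gelfond's criterion, which is a consequence of a theorem of Davenport and Schmidt \cite[Theorem 2b]{DaSc}. For each $J$ there are arbitrarily large $H$ such that $|S(\theta)|\geq H^{-2J}$ for every non-zero integer polynomial $S$ of degree at most $J$ and height at most $H$.

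Put $\tau_1=\kappa/20$, $\tau_2=1/k(\tau_1)$ and $K=2\max(k(\tau_1),k(\tau_2))+1$. For large $X$, let $\mathcal{F}$ be the set of primitive irreducible homogeneous polynomials in $\mathbb{Z}[\mathsf{a},\mathsf{b},\mathsf{c}]$ of degree at most $K$ and height at most $X^{K+1}$, taken up to sign. For $u_i,u_i'\in\PP_X$, the polynomial
$$P=\ell_{u_1}\cdots\ell_{u_K}-\ell_{u_1'}\cdots\ell_{u_K'}$$
has height $O(X^K)$. If $P\neq0$, then all its factors have height $O(X^K)$ as well. So $P$ is an integer times a product of at most $K$ elements of $\mathcal{F}$. The left side of \eqref{Model} lies between $X^{-K}|P(Q)|$ and $|P(Q)|$.

Let $C_1,C_2\in\mathcal{F}$ be distinct. Substitute $\mathsf{a}=a$, and eliminate the variable not corresponding to $\theta$ by taking a resultant (this is unnecessary if one of the $C_i$ does not involve it). We obtain a non-zero integer polynomial $S=B_1C_1+B_2C_2$ in the remaining variable. Here $S,B_1,B_2$ have degree at most $J$ and height at most $X^J$, for some $J=J(K)$. Choose $X$ so that $H=X^J$ is one of the values supplied by Gelfond's criterion. It follows that there is a constant $A=A(K)\geq1$ such that
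\begin{equation}\label{OneCurve}
\text{at most one }C\in\mathcal{F}\text{ satisfies }|C(Q)|<X^{-A}.
\end{equation}
Put $A'=20K(A+1)$. One of the two alternatives below occurs for an unbounded set of such $X$. It determines $\eps$ and $\mathcal{T}$.

\smallskip
\emph{(i) Every $C\in\mathcal{F}$ satisfies $|C(Q)|\geq X^{-2A'}$.} Take $T=X^{6KA'}$. Then $q(v)=\ell_v$, with values in $\mathbb{Q}(\mathsf{a},\mathsf{b},\mathsf{c})^\times$, is a model of order $K$. Let $\V=\{v:1\leq x_v\leq2\}$ and $\Or(v)=\{v\}$. By unique factorization there are no irregular solutions, and (b) is clear. So we have a $(\tau_1,k(\tau_1))$-resonator.

\smallskip
\emph{(ii) Some $C\in\mathcal{F}$ satisfies $|C(Q)|<X^{-2A'}$.} Take $T=X^{A'}$. If $C\mid P$, then $|P(Q)|\leq T^{-3/2}$. Otherwise $|P(Q)|\geq X^{-AK}$, by \eqref{OneCurve}. Moreover $C\neq\pm\ell_v$ for all $v$, since $Q(v)\geq1$. Hence \eqref{Model} holds if we let $q(v)$ be the image of $\ell_v$ in the fraction field of $\mathbb{Q}[\mathsf{a},\mathsf{b},\mathsf{c}]/(C)$.

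Let $\mathcal{C}\subset\mathbb{P}^2(\mathbb{C})$ be an irreducible component of the curve $C=0$. It is not one of the lines $\ell_v=0$. Let $Z_v$ be the intersection cycle of $\mathcal{C}$ with $\ell_v=0$. These cycles are effective and all have the same positive degree. A relation $\prod q(u_i)=\prod q(u_i')$ implies $\sum Z_{u_i}=\sum Z_{u_i'}$. In particular, by \eqref{TwoLines}, $q$ takes each value at most twice, so it is a model.

For each $v$, let $S_v$ consist of two points of the support of $Z_v$, or of the whole support if this is a single point. By \eqref{TwoLines}, at most two other lines $\ell_w=0$ meet $S_v$; call these $w$ the neighbours of $v$. Select the vectors with $1\leq x_v\leq2$ independently with probability $1/2$, and retain those selected vectors which have no selected neighbour. Each vector is retained with probability at least $1/8$. Hence there is a set $\V_0$ with $\mu(\V_0)\geq\kappa/10$ in which no element is a neighbour of another. For $v\in\V_0$ put $\Or(v)=\{w\in\PP_X:Z_w=Z_v\}$. These sets are disjoint and have at most two elements.

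Consider a solution of \eqref{Relation} as in (a), with $v_i,v_i'\in\V_0$, and suppose that $v$ occurs $e\geq1$ times among the $v_i$. No $Z_{v_l'}$ meets $S_v$, so $Z_{w'}\geq eZ_v$ at the points of $S_v$. If $|S_v|=2$, the lines of $w'$ and $v$ share two points, so $w'=v$. If $|S_v|=1$, comparing degrees gives $Z_{w'}=Z_v$. In both cases $e=1$ and $w'\in\Or(v)$. Since the sets $\Or(v)$ are disjoint, we get $j=1$. By symmetry $w\in\Or(v_1')$. Thus there are no irregular solutions.

To arrange (b), label $v\in\V_0$ by $q(w)/q(v)$ if $\Or(v)=\{v,w\}$ with $w\ne v$, and by a special symbol if $\Or(v)=\{v\}$. Suppose that the vectors carrying some label have measure at least $\tau_2$. Taking $\V$ to be this class makes every $\nu_r$ constant, and gives a $(\tau_2,k(\tau_2))$-resonator. Otherwise, let $\V$ be $\V_0$ with the class of label $1$ removed. Then $\mu(\V)\geq\kappa/10-\tau_2\geq\tau_1$ and $\nu_1=1$, while every other $\nu_r$ is supported on a set of measure less than $1/k(\tau_1)$. This gives a $(\tau_1,k(\tau_1))$-resonator.

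\medskip
\noindent\textbf{Case 2}: $Q$ is algebraic.

Here we take $q(v)=Q(v)\in\mathbb{R}^\times$. Any three of the forms $\ell_v$ are linearly independent. So if $Q$ took the same value at three elements of $\PP$, it would be rational. By Liouville's inequality, $q$ is therefore a model of any prescribed order for all large $T$, once $\eps$ is small enough. We shall construct a resonator with $\tau$ depending only on $Q$; we then take $k=k(\tau)$ and choose $\eps$ accordingly.

Write $Q(x,y)=a(x-\omega y)(x-\overline{\omega}y)$. Since $Q$ is not rational, $\omega$ has degree $d\geq3$. Let $\Phi$ be the primitive irreducible integral binary form of degree $d$ with $\Phi(\omega,1)=0$. Taking norms in \eqref{Relation} gives
\begin{equation}\label{Norms}
|\Phi(w)\Phi(v_1)\cdots\Phi(v_j)|=|\Phi(w')\Phi(v_1')\cdots\Phi(v_j')|.
\end{equation}
Let $\mathcal{G}$ be the subgroup of $\mathrm{PGL}_2(\mathbb{Q})$ preserving $\Phi$ up to a scalar. It permutes the roots of $\Phi$ faithfully, so it is finite, and hence of order at most $12$. It acts on $\PP=\mathbb{P}^1(\mathbb{Q})$, and we put $\Or(v)=\mathcal{G}v$.

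Set $R=e^{1/(2\delta)}$ and $\eta=1/(1000d)$. Then $|v|\asymp R^{x_v}$, $X=R^{2\eps G}$ and $\delta=R^{o(1)}$. Here and below, $o(1)$ refers to $T\to\infty$ with $G$ and $k$ fixed. Let
$$\V_1=\{v:\ 1\leq x_v\leq1+\eta,\ |\Phi(v)|\geq R^{d-\eta}\}.$$
The last condition only excludes vectors whose direction is within $O(R^{-\eta})$ of a real root of $\Phi$. Hence $\mu(\V_1)=\kappa\eta+o(1)$. We say that $v\in\V_1$ is \emph{linked} to $u\in\PP$ if
$$x_u\leq1+2\eta\qquad\text{and}\qquad\gcd(\Phi(v),\Phi(u))\geq R^{d-6d\eta}.$$

The next lemma follows the treatment of values of binary forms in \cite{StXi}.

\begin{lem}\label{Linked}
The set of $v\in\V_1$ linked to some $u\notin\mathcal{G}v$ has measure $o(1)$.
\end{lem}

\begin{proof}
If $v$ is linked to $u$, then $s_1\Phi(v)=s_2\Phi(u)$ for some non-zero integers $s_1,s_2\ll R^{8d\eta}$. For given $s_1,s_2$, this equation defines a non-singular surface of degree $d$ in $\mathbb{P}^3$. By a theorem of Heath-Brown \cite[Theorem 10]{HB}, the number of rational points of height at most $B$ on such a surface which lie on none of its lines is at most $B^{4/3+16/(9d)+o(1)}\leq B^{52/27+o(1)}$, uniformly in the coefficients.

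The surface contains $O(1)$ lines, and a line not defined over $\mathbb{Q}$ has at most one rational point. As $\Phi$ has no rational root, a line defined over $\mathbb{Q}$ is the graph of an element of $\mathrm{GL}_2(\mathbb{Q})$, whose class lies in $\mathcal{G}$. So the number of $v$ in question is at most
$$R^{16d\eta+(1+2\eta)52/27+o(1)}\ll R^{1.95}.$$
Each has $\mu(v)\leq R^{-2}$.
\end{proof}

The following divisibility argument is similar in spirit to those of \cite{KSX} and \cite{WaXu} for polynomials in one variable.

\begin{lem}\label{Divisors}
Let $1\leq j\leq2k$. Consider the tuples $(u_0,\dots,u_j)\in\PP_X\times\V_1^j$ for which there is a vector $v\in\V_1$, linked to none of the $u_i$, such that $\Phi(v)\mid\Phi(u_0)\cdots\Phi(u_j)$. Their total measure, with respect to the product of copies of $\mu$, is at most $R^{-2\eta+o(1)}$.
\end{lem}

\begin{proof}
Let $f\leq R^{O(1)}$ be a positive integer. The form $\Phi$ has $O(d^{\,\omega(f)})=R^{o(1)}$ roots in $\mathbb{P}^1(\mathbb{Z}/f\mathbb{Z})$, where $\omega(f)$ is the number of prime factors of $f$. So the primitive $u$ with $f\mid\Phi(u)$ lie in $R^{o(1)}$ lattices of index $f$. Two non-proportional vectors of such a lattice have determinant at least $f$ in absolute value. Hence the lattice contains $O(1+B^2/f)$ primitive vectors of length at most $B$. It follows that
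\begin{equation}\label{Congr}
\mu\{u:\ y\leq x_u<y+\delta,\ f\mid\Phi(u)\}\leq R^{o(1)}\big(f^{-1}+R^{-2y}\big).
\end{equation}

Fix $v\in\V_1$. Fix also a factorization $|\Phi(v)|=f_0\cdots f_j$ with $f_i\mid\Phi(u_i)$, and ranges $y_i\leq x_{u_i}<y_i+\delta$, where $y_i\geq1$ for $i\geq1$. There are $R^{o(1)}$ choices for the factorization and the ranges. Write $f_i=R^{\alpha_i}$, so that $\sum\alpha_i\geq d-\eta$ and $\alpha_i\leq dy_i+o(1)$. By \eqref{Congr}, the corresponding tuples have measure at most $R^{-\Sigma+o(1)}$, where
$$\Sigma=\sum_{i=0}^j\min(\alpha_i,2y_i),\qquad\text{and}\qquad\min(\alpha_i,2y_i)\geq\frac{2\alpha_i}{d}-o(1).$$
Since $|\V_1|\ll R^{2+2\eta}$, it suffices to show that $\Sigma\geq2+4\eta-o(1)$.

Suppose first that some $\alpha_i\geq d-6d\eta$. As $v$ is not linked to $u_i$, we have $x_{u_i}>1+2\eta$, and the $i$-th term alone gives the bound. So assume that $\alpha_i<d-6d\eta$ for all $i$. If $\alpha_i\geq2$ for some $i\geq1$, then
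$$\Sigma\geq2+\frac2d(d-\eta-\alpha_i)-o(1)\geq2+\frac2d(6d-1)\eta-o(1).$$
Otherwise the $i$-th term equals $\alpha_i$ for every $i\geq1$, and
$$\Sigma\geq\frac2d\sum_{i\geq0}\alpha_i+\Big(1-\frac2d\Big)\sum_{i\geq1}\alpha_i-o(1)\geq2-\frac{2\eta}{d}+\frac{(6d-1)\eta}{3}-o(1).$$
Since $d\geq3$, both bounds suffice.
\end{proof}

We now construct $\V$. Remove from $\V_1$ the set in Lemma \ref{Linked}. Represent each $g\in\mathcal{G}$ by an integer matrix. For primitive $v$, the greatest common divisor $\gamma_g(v)$ of the coordinates of $gv$ divides $\det g$. By the pigeonhole principle we may pass to a subset on which each $\gamma_g$ is constant, and then keep one vector from each orbit of $\mathcal{G}$. This loses only a bounded factor in measure.

On the resulting set, the ratio of the values of $q$ at the elements $gv$ and $v$ of $\PP$ is $\gamma_g^{-2}Q(gv)/Q(v)$. As a function on $\mathbb{P}^1$, this is either constant or takes each value at most twice. Remove the $O(1)$ vectors which are fixed by a non-trivial element of $\mathcal{G}$, or at which a non-constant ratio equals one of the constant ratios. Call the remaining set $\V$.

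We have $\mu(\V)\geq\tau$ for some $\tau=\tau(Q)>0$. The sets $\Or(v)$ are disjoint, and they lie in $\PP_X$ because $\eps G\geq3$. Each $\nu_r$ is either constant or supported on $O(1)$ vectors, so (b) holds.

It remains to check (a). By a theorem of Bombieri and Schmidt \cite{BoSc}, the equation $|\Phi(u)|=f$ has $O(d^{\,1+\omega(f)})$ primitive solutions. Together with \eqref{Norms} and the divisor bound, this shows that a given right side of \eqref{Relation} corresponds to at most $R^{o(1)}$ left sides. By Lemma \ref{Divisors}, the solutions in which some $v_i$ is linked to none of $w',v_1',\dots,v_j'$ therefore have total weight at most $R^{-2\eta+o(1)}$. The weight is unchanged when the two sides are interchanged, so the same bound holds with their roles reversed.

In every other solution, each $v_i$ is linked to a vector on the right side. That vector lies in $\Or(v_i)$, so it can only be $w'$. Hence all the $v_i$ equal a single $v$, with $w'\in\Or(v)$. Likewise all the $v_i'$ equal a single $v'$, with $w\in\Or(v')$. If $j=1$ the solution is regular. If $j\geq2$, the total weight of these solutions is
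$$\ll\sum_{v\in\V}\mu(v)\sum_{v'\in\V}\mu(v')^2\ll R^{-2}.$$
Since $\delta=R^{o(1)}$, condition (a) holds for all large $T$. This completes the proof. \qed

\section{Proof of Theorem \ref{Generic}}\label{SecGeneric}

We argue along a sequence with $\delta\to0$ and $G\to\infty$. We may assume that $N(\delta,T)\leq T/\delta$.

Let $q(v)$ be $Q(v)$ regarded as a linear form in the coefficients of $Q$. For distinct $v\in\PP$ these linear forms are not proportional, so they are multiplicatively independent. Since $Q$ is Diophantine, $q$ is a model of order $K$ whenever $X$ is at most a sufficiently small power of $T$, depending on $K$. We fix $\eps$ so that $q$ is a model of order $1$. Then \eqref{MeanSq} holds and Proposition \ref{Compare} applies.

Let $\vartheta$ be uniformly distributed on $[0,2\pi]$ and independent of $t$. We first show that $e^{i\vartheta}h_t$ converges in distribution, as a random holomorphic function on $\re(z)>1$, to the Gaussian analytic function $\mathcal{H}$ with
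$$\ex\big(\mathcal{H}(z)\overline{\mathcal{H}(z')}\big)=\kappa\int_0^\infty e^{-(z+\overline{z'})x}\,dx=\frac{\kappa}{z+\overline{z'}}.$$
Tightness follows from \eqref{MeanSq}. For fixed $B$, the terms of $h_t(z)$ with $x_v>B$ have mean square $O(e^{-2B})+o(1)$. The remaining sum has length $e^{B/\delta}=T^{o(1)}$, so \eqref{Diagonal} applies to it in every fixed order. After multiplication by $e^{i\vartheta}$, its mixed moments are therefore, up to $o(1)$, those of
$$\sum_{x_v\leq B}\sqrt{\mu(v)}\,e^{-zx_v}\mathbb{X}(v),$$
where the $\mathbb{X}(v)$ are independent and uniformly distributed on the unit circle. Since $\mu(v)\leq\delta\to0$, these moments tend to Gaussian moments, with covariance given by \eqref{Mass}. Letting $B\to\infty$ proves the convergence.

By the Edelman--Kostlan formula \cite[\S2.4]{HKPV}, the zeros of $\mathcal{H}$ have intensity
\begin{equation}\label{EK}
\frac1{4\pi}\Delta\log\frac{\kappa}{2\,\re(z)}=\frac1{4\pi\,\re(z)^2}.
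\end{equation}

Fix $0<\eta<1/4$. Choose $y_1\in[1+\eta,1+2\eta]$ and $y_2\in[1/\eta,1/\eta+1]$ uniformly at random, independently of each other and of everything else. Let $\mathcal{R}$ be the rectangle $y_1\leq\re(z)\leq y_2$, $0\leq\im(z)\leq1$. Denote by $n_F$, $n_h$ and $n_{\mathcal{H}}$ the numbers of zeros in $\mathcal{R}$ of $F(\delta z+it)$, $h_t(z)$ and $\mathcal{H}(z)$.

Let $0<\xi<\eta/2$. There are $O(T/\delta)$ zeros of $F$ with $\beta>\delta$ and $T-1\leq\gamma\leq2T+1$. For each of them, the probability that it gives a zero of $F(\delta z+it)$ within $\xi$ of $\partial\mathcal{R}$ is $O_\eta(\xi\delta/T)$. So outside an event of probability $O_\eta(\xi)$, the function $U(\delta z+it)$ is harmonic within $\xi$ of $\partial\mathcal{R}$. By the mean value property, its maximum on $\partial\mathcal{R}$ is then at most $\xi^{-2}$ times its integral over the rectangle
$$1+\eta/2\leq\re(z)\leq1/\eta+2,\qquad|\im(z)|\leq2.$$
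By \eqref{UMean}, this integral has expectation $O_\eta(1)$. As $\xi$ is arbitrary and $Ge^{-\eps\eta G}\to0$, it follows from \eqref{CompareEst} that
$$\max_{z\in\partial\mathcal{R}}\Big|h_t(z)\,\delta\frac{F'}{F}(\delta z+it)-h_t'(z)\Big|\longrightarrow0\qquad\text{in probability}.$$

Almost surely $\mathcal{H}$ has no zero on $\partial\mathcal{R}$. Hence $1/\min_{\partial\mathcal{R}}|h_t|$ is bounded in probability, and $n_h$ converges in distribution to $n_{\mathcal{H}}$. By the argument principle, $n_F=n_h$ with probability $1-o(1)$. Fatou's lemma and \eqref{EK} now give
$$\liminf\,\ex(n_F)\geq\ex(n_{\mathcal{H}})\geq\frac1{4\pi}\Big(\frac1{1+2\eta}-\eta\Big).$$
On the other hand, $\ex(n_F)\leq(\delta/T)\big(N(\delta,T)+O(L)\big)$. Letting $\eta\to0$ proves \eqref{GenericEst}.

Finally, since \eqref{GenericEst} holds along every sequence with $\delta\to0$ and $G\to\infty$, there is a fixed $G\geq1$ such that $N(G/L,T)\geq TL/(8\pi G)$ for all large $T$. This gives the last assertion of the theorem. \qed

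\end{document}
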